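\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gb}{\dot{\mathfrak{g}}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tI}{\widetilde{I}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Psib}{\boldsymbol{\Psi}}
\newcommand{\Lsh}{L^{\mathrm{sh}}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pos}{pos}

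\begin{document}

\title[Rational characters and chamber modules]
{Rational characters and chamber modules\\ for quantum affine Borel algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hernandez and Jimbo showed that a simple highest $\ell$-weight module over the Borel subalgebra of a non-twisted quantum loop algebra has finite dimensional weight spaces exactly when its highest $\ell$-weight is rational. We prove that its character is then a rational function as well, and we find the optimal denominator in terms of the numbers of zeros and poles. The proof expresses the $q$-character of every simple module, in every type, through explicit series attached to the unfolded Dynkin diagram. It also gives the extended $QQ$-system and Baxter relations conjectured by Frenkel and Hernandez, previously known in simply-laced types and in rank two, and the Mukhin--Young character formula in type $F_4$.
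\end{abstract}

\maketitle

\section{Introduction}

The Borel subalgebra $U_q(\bo)$ of a quantum loop algebra $U_q(\g)$ has many representations which do not extend to $U_q(\g)$. Those in the category $\cO$ of Hernandez and Jimbo \cite{HJ} account for Baxter's relations in quantum integrable models \cite{FH1}, and are closely tied to cluster algebras \cite{HL,GHL} and shifted quantum groups \cite{H}.

We start from the classification in \cite[Theorem 3.11]{HJ}. Assume that $\g$ is non-twisted and $q$ is not a root of unity. Each tuple $\Psib=(\Psi_i(z))_{i\in I}$ of invertible power series is the highest $\ell$-weight of a simple $U_q(\bo)$-module $L(\Psib)$, and this module lies in $\cO$ if and only if all the $\Psi_i(z)$ are rational. The basic examples are the modules $L^\pm_{i,a}=L(\Psi_{i,a}^{\pm1})$, where $\Psi_{i,a}$ has $i$-th component $1-az$ and all other components $1$. They are limits of Kirillov--Reshetikhin modules, and their characters were computed in \cite{HJ}. The product form
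\[
\chi(L^\pm_{i,a})=\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-(\omega_i^\vee,\alpha)}
\]
was conjectured in \cite{MY} and is now known in all types \cite{Le,N1}. Here $(\omega_i^\vee,\alpha)$ is the coefficient of $\alpha_i$ in the positive root $\alpha$.

Two questions arise from this picture.
\begin{enumerate}
\item[(i)] Does the rationality of $\Psib$ force the character of $L(\Psib)$ to be rational, and with which denominator?
\item[(ii)] Which other simple modules have closed character and $q$-character formulas?
\end{enumerate}

Our main result, Theorem \ref{main}, answers (i). Let $\nu_i^+$ and $\nu_i^-$ be the degrees of the numerator and the denominator of $\Psi_i(z)$, and put $\nu^\pm=\sum_i\nu_i^\pm\omega_i^\vee$. We prove that the normalized character of every simple module in $\cO$ has the form
\[
\tilde\chi(L(\Psib))=\frac{N_{\Psib}}{\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{\max\{(\nu^+,\alpha),\,(\nu^-,\alpha)\}}},
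\]
where $N_{\Psib}$ is a \emph{polynomial}. For zeros and poles in general position $N_{\Psib}=1$, so for no value of $\nu^\pm$ can an exponent be lowered.

For (ii), let $T_w$ ($w\in W$) be the braid group operators on $\ell$-weights of \cite{FH2}, and let $Z$ be a polynomial $\ell$-weight of degree $\lambda$. In Theorem \ref{chamber} we give an explicit series for the $q$-character of the \emph{chamber module} $L(T_wZ)$, and we show that
\[
\tilde\chi(L(T_wZ))=\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-|(w\lambda,\alpha)|}.
\]
The modules $L^\pm_{i,a}$ are the cases where $\lambda$ is fundamental and $w$ is $1$ or $w_0$. We deduce, in all types, the extended $QQ$-system and the extended Baxter relations conjectured by Frenkel and Hernandez \cite{FH2}. We also obtain the formula conjectured by Mukhin and Young \cite{MY} for least affinizations of generic parabolic Verma modules in type $F_4$.

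Both answers come from Theorem \ref{basis}. It says that the $q$-characters of the simple modules of shifted quantum affine algebras form a basis of a ring generated by matrix coefficients of an infinite product in a simply-laced group. The Dynkin diagram of this group is the unfolding of the original one. The key step is asymptotic: we let one spectral parameter in a $q$-character run off to infinity, and we show that the limit is a sum of $q$-characters of simple modules.

The closest earlier work is that of Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes \cite{KLLPW}. In types $ADE$ they identify the Grothendieck ring of the shifted category $\cO$ with a Cox ring built from Bott--Samelson varieties, construct a group action on it, and prove the extended $QQ$-system. In those types Theorems \ref{basis} and \ref{chamber} and Proposition \ref{action} are essentially theirs, and the link with Bott--Samelson varieties is due to them. Their proofs rest on the equivalence with KLRW algebras in \cite{KTWWY}, whose restriction functors our asymptotic operators imitate. We do not use that equivalence. In types $BCFG$, the unfolded Lie algebra was related to the shifted category $\cO$ by Varagnolo and Vasserot \cite{VV}, and the unfolded combinatorics goes back to the Q-data of \cite{FO}. The cluster algebras for these types are constructed in \cite{GHL}. The conjectures of \cite{FH2} were proved there in rank two.

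To our knowledge, Theorem \ref{main} is new in simply-laced as well as non-simply-laced types, Theorem \ref{basis} is new in types $BCFG$, and the conjectures of \cite{FH2} were open in types $B_n$, $C_n$ ($n\ge3$) and $F_4$. For the leading asymptotics of characters of truncated shifted Yangians, see \cite{LL}. We do not compute $N_{\Psib}$ for arbitrary $\Psib$; that problem contains the character problem for all finite dimensional simple modules.

Section \ref{back} collects the results we quote and describes the unfolding. In Section \ref{cato} we state the main theorem and prove a locality property of $q$-characters. The asymptotic operators and the basis theorem occupy Section \ref{asym}. Chamber modules are treated in Section \ref{cham}, and Section \ref{rat} completes the proof of the main theorem.

\section{Borel algebra, shifted algebras and unfolding}\label{back}

\subsection{Notation}

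Let $\gb$ be the finite dimensional simple Lie algebra underlying $\g$, with simple roots $\alpha_i$ and fundamental weights $\omega_i$ ($i\in I$), positive roots $\Delta_+$ and Weyl group $W$. We write $(\alpha,\alpha)=2d_\alpha$, normalized so that the smallest $d_\alpha$ is $1$, and we put
\[
d_i=d_{\alpha_i},\quad B_{ij}=(\alpha_i,\alpha_j)=d_iC_{ij},\quad \alpha^\vee=\alpha/d_\alpha,\quad \omega_i^\vee=\omega_i/d_i,\quad q_i=q^{d_i}.
\]
Let $P^\vee=\bigoplus_i\Z\omega_i^\vee$ and $r^\vee=\max d_i$. Let $h^\vee$ be the dual Coxeter number, and define $\bar\imath$ by $w_0\alpha_i=-\alpha_{\bar\imath}$. Formal exponentials of weights are written $[\lambda]$.

A rational $\ell$-weight is an $I$-tuple of rational functions which are regular and non-zero at $0$. It is the product of a constant and a \emph{monomial} $M=\prod\Psi_{i,a}^{u_{i,a}(M)}$. We call $M$ \emph{polynomial} if all $u_{i,a}(M)\ge0$. In general $M=M^+/M^-$ with $M^\pm$ polynomial and coprime. Put $\deg M=\sum u_{i,a}(M)\omega_i^\vee$.

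For $k=(i,a)\in I\times\C^\times$ we set
\begin{gather*}
k^\pm=(i,aq_i^{\pm2}),\qquad k^*=(\bar\imath,aq^{r^\vee h^\vee}),\\
N(k)=\{(j,aq_i^{C_{ij}+2t}) : j\ne i,\ 0\le t<-C_{ij}\},\\
X_k=\Psi_k^{-1}\Psi_{k^-}^{-1}\prod_{l\in N(k)}\Psi_l,\qquad
A_k=\prod_{j\in I}\Psi_{j,aq^{-B_{ij}}}\Psi_{j,aq^{B_{ij}}}^{-1}.
\end{gather*}
Thus $A_k$ is the usual $A_{i,a}$ without its constant factor $[\alpha_i]$, and
\begin{equation}\label{AX}
A_k^{-1}=X_k/X_{k^+}.
\end{equation}
We extend $\Psi_k\mapsto\Psi_{k^*}$ to an automorphism $M\mapsto M^*$ of the group of monomials.

\subsection{Shifted algebras}

The shifted quantum affine algebra \cite{FT} attached to $\mu\in P^\vee$ has the Drinfeld presentation of $U_q(\g)$, except that the leading term of $\phi_i^-(z)$ is an invertible element times $z^{(\mu,\alpha_i)}$. We write $\phi_i^+(z)=\phi_{i,0}^+\exp((q-q^{-1})\sum_{s>0}h_{i,s}z^s)$, and define $h_{i,s}$ for $s<0$ similarly from $\phi^-_i(z)$. Besides the commutativity of the $\phi^\pm_{i,m}$, we only need the relations
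\begin{equation}\label{rel}
\begin{gathered}
\phi^+_{i,0}x^\pm_{j,m}=q^{\pm B_{ij}}x^\pm_{j,m}\phi^+_{i,0},\qquad
[h_{i,s},x^\pm_{j,m}]=\pm\frac{[sB_{ij}]_q}{s}x^\pm_{j,m+s},\\
[x^+_{i,m},x^-_{j,n}]=\delta_{ij}\frac{\phi^+_{i,m+n}-\phi^-_{i,m+n}}{q_i-q_i^{-1}}.
\end{gathered}
\end{equation}

Let $\Lsh(M)$ be the simple module of highest $\ell$-weight $M$ over the algebra with $\mu=\deg M$. Multiplying $M$ by a constant only shifts the weights of $L(M)$ and $\Lsh(M)$, so it suffices to consider monomials. As in \cite{HJ}, $\chi_q$ denotes the $q$-character and $\tilde\chi$ the character divided by its highest term. We quote three results.

\begin{thm}[\cite{H}]\label{thH}
The weight spaces of $\Lsh(M)$ are finite dimensional, and on each of them $\phi_i^\pm(z)$ are expansions of one rational function $\phi_i(z)$. Up to constants, the $\ell$-weights of $\Lsh(M)$ are products of $M$ with various $A_k^{-1}$. If $M$ is polynomial, then $\dim\Lsh(M)=1$. The product $\chi_q(\Lsh(M))\chi_q(\Lsh(M'))$ is the $q$-character of a module of highest $\ell$-weight $MM'$, the fusion product.
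\end{thm}

\begin{thm}[\cite{HZ}]\label{thHZ}
Up to constants, the $\ell$-weights of $\Lsh(\Psi_k^{-1})$ are products of $\Psi_{k^*}$ with various $X_l$.
\end{thm}

Indeed, by \cite[Theorem 5.4]{HZ} this module factors through the truncation with parameter $\Psi_{k^*}$. The series defining the truncation therefore have polynomial eigenvalues, and each of their roots contributes one factor $X_l$.

\begin{thm}[\cite{HN,N1,N2}]\label{thHN}
For every monomial $M$,
\[
\chi_q(L(M))=\chi_q(\Lsh(M))\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-\max\{0,(\deg M,\alpha)\}}.
\]
\end{thm}

The last theorem is used only to transfer results from $\Lsh(M)$ to $L(M)$.

Let $\chi_M$ be $\chi_q(\Lsh(M))$ with all constant factors erased. No information is lost, since each $A_{i,a}^{-1}$ carries the constant $[-\alpha_i]$. We compare formal sums coefficientwise. By Theorem \ref{thH}, $\chi_M\chi_{M'}$ is a possibly infinite sum of series $\chi_{M''}$, among which is $\chi_{MM'}$. Hence
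\begin{equation}\label{upper}
0\le\chi_M\le M^+\prod_k\bigl(\chi_{\Psi_k^{-1}}\bigr)^{u_k(M^-)}.
\end{equation}

\subsection{The unfolded diagram}

Fix a finite union $\Omega\subset\C^\times$ of cosets of $q^\Z$ containing all spectral parameters under discussion, and a map $h:\Omega\to\Z$ with $h(aq)=h(a)+1$. Put $J=I\times\Omega$. Let $\cM$ be the group generated by the $\Psi_k$, and $\cX$ the monoid generated by the $X_k$, for $k\in J$. Theorem \ref{thHZ} and \eqref{upper} show that for $M\in\cM$,
\begin{equation}\label{supp}
\chi_M\text{ is supported on }Z\cX,\qquad Z=M^+(M^-)^*.
\end{equation}

The \emph{colour} $c(k)$ of $k\in J$ is its orbit under $k\mapsto k^\pm$. Let $\tI=\bigsqcup_{i\in I}\tI_i$ be the finite set of colours. We join the colours of $(i,a)$ and $(j,b)$ by an edge, written $\sim$, if
\[
C_{ij}<0\quad\text{and}\quad b/a\in q^{B_{ij}+2\min(d_i,d_j)\Z}.
\]
This condition is symmetric and depends only on the colours. Put $\pos(i,a)=h(a)-d_i$, and order $J$ totally so that $\pos$ is non-decreasing. Then $J\simeq\Z$ as an ordered set. The predecessor of $k$ is written $k-1$.

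\begin{lem}\label{word}
The graph $\tI$ is a disjoint union of Dynkin diagrams. They have the type of $\gb$ if $\gb$ is simply-laced, and type $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$ if $\gb$ has type $B_n$, $C_n$, $F_4$, $G_2$ respectively. Elements of adjacent colours have different positions. The set $N(k)$ consists of the largest $l<k$ of each colour adjacent to $c(k)$.
\end{lem}

\begin{proof}
Let $k=(i,a)$ and $C_{ij}<0$. Either $C_{ij}=-1$ and $d_j\le d_i$, or $d_i=1$ and $d_j=-C_{ij}$. In both cases $c(k)$ has exactly $-C_{ij}$ neighbours in $\tI_j$, namely the colours of the elements $l=(j,aq_i^{C_{ij}+2t})$ of $N(k)$. This determines the components of $\tI$. The difference $\pos(k)-\pos(l)$ is $d_j$ in the first case and $2d_j-1-2t$ in the second. Hence $\pos(l)<\pos(k)<\pos(l^+)$, which gives the other assertions.
\end{proof}

It follows that
\begin{equation}\label{uX}
u_k(X_l)=\begin{cases}-1&\text{if }l\in\{k,k^+\},\\ 1&\text{if }k<l<k^+\text{ and }c(l)\sim c(k),\\ 0&\text{otherwise.}\end{cases}
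\end{equation}
By triangularity the $X_k$ are multiplicatively independent, and by \eqref{AX} so are the $A_k$.

Let $\tG$ be the simply connected semisimple group with diagram $\tI$. We denote its Lie algebra by $\tg$, its Weyl group by $\tW$, and its Chevalley generators, simple roots and fundamental weights by $e_c,f_c,h_c$, $\beta_c$ and $\varpi_c$, with $(\beta_c,\beta_c)=2$. Let $V_c$ be the fundamental module with highest weight vector $v_c$. For $w\in\tW$, let $\dot w\in\tG$ be the product, along a reduced word, of the elements $\dot s_c=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ of the root subgroups $SL_2$. Then $\dot s_cv_c=f_cv_c$, and $\dot wv_c$ depends only on $w\varpi_c$.

We need two additive functions on $\cM$ and a shift:
\[
\wt\Psi_k=\varpi_{c(k)},\qquad \rho(\Psi_{i,a})=-\tfrac12h(a)\omega_i^\vee,\qquad \tau(i,a)=(i,aq^{-2}).
\]
For $k=(i,a)$, direct computation gives $\wt X_k=-\beta_{c(k)}$, $\wt A_k=0$ and
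\begin{equation}\label{rho}
\rho(A_k)=\alpha_i,\qquad \rho(X_k)=\tfrac12\pos(k)\alpha_i^\vee,\qquad \rho(\tau M)=\rho(M)+\deg M.
\end{equation}
The shift $\tau$ induces a diagram automorphism $\sigma$ of $\tG$ which preserves each $\tI_i$. Define a linear map $p$ by $p(\varpi_c)=\omega_i^\vee$ for $c\in\tI_i$. Then $p(\beta_c)=\alpha_i^\vee$ and $\deg=p\circ\wt$. The next lemma lists the standard facts on folding that we use.

\begin{lem}\label{fold}
The assignment $s_i\mapsto\prod_{c\in\tI_i}s_c$ embeds $W$ in $\tW$, preserves longest elements, and makes $p$ equivariant. The subalgebra $\n\subset\tg$ generated by the $f_c$ decomposes as
\[
\n=\bigoplus_{\alpha\in\Delta_+}\n_\alpha,\qquad \n_\alpha=\bigoplus_{p(\beta)=\alpha^\vee}\tg_{-\beta}.
\]
Each $\n_\alpha$ is abelian and $\sigma$-stable, and $\sigma^{d_\alpha}=1$ on it. For every weight $\lambda$ of $\tg$,
\begin{equation}\label{orbit}
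\sum_{p(\beta)=\alpha^\vee}(\lambda,\beta)=(p(\lambda),\alpha).
\end{equation}
Here $\beta$ runs over roots of $\tg$.
\end{lem}

\begin{proof}
The roots above $\alpha_i^\vee$ are the mutually orthogonal $\beta_c$ with $c\in\tI_i$. So the assertions on $\n_\alpha$ and \eqref{orbit} are clear for $\alpha=\alpha_i$, and \eqref{orbit} gives $p\tilde s_i=s_ip$ for $\tilde s_i=\prod_{c\in\tI_i}s_c$. The sign of a root $\beta$ can be read from $p(\beta)$. Hence a product of the $\tilde s_i$ which represents $1$ (resp.\ $w_0$) in $W$ preserves (resp.\ reverses) all signs. This proves the first sentence.

Only the roots $\pm\beta_c$, $c\in\tI_i$, change sign under $\tilde s_i$. Applying a word for $w_0$ letter by letter, we see that every root is $W$-conjugate to a simple root. Since $\sigma$ fixes $\dot w$ for $w\in W$, the remaining assertions follow by conjugation from the case $\alpha=\alpha_i$.
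\end{proof}

\section{Characters in category $\cO$}\label{cato}

\subsection{Rational characters}

We can now state the refinement of \cite[Theorem 3.11]{HJ}.

\begin{thm}\label{main}
Let $\Psib$ be a rational $\ell$-weight with monomial part $M$, and let $\nu^\pm=\deg M^\pm$. There is a polynomial $N_{\Psib}$ in the $[-\alpha_i]$, with integer coefficients and constant term $1$, such that
\begin{align}
\tilde\chi(L(\Psib))&=N_{\Psib}\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-\max\{(\nu^+,\alpha),(\nu^-,\alpha)\}},\label{mainB}\\
\tilde\chi(\Lsh(\Psib))&=N_{\Psib}\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-(\nu^-,\alpha)}.\label{mainS}
\end{align}
If no coset of $q^\Z$ contains both a zero of some $\Psi_i(z)$ and a pole of some $\Psi_j(z)$, then $N_{\Psib}=1$.
\end{thm}

The two formulas are equivalent by Theorem \ref{thHN}. We prove \eqref{mainS} in Section \ref{rat}, after describing the series $\chi_M$.

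\subsection{Locality}

For a finite subset $\Sigma\subset J$, let $\cA_\Sigma$ be the group generated by the $A_k$, $k\in\Sigma$. By \eqref{AX}, every coset of $\cA_\Sigma$ meets every set $Z\cX$ in finitely many monomials. Let $\chi_M^\Sigma$ be the part of $\chi_M$ supported on $M\cA_\Sigma$. It is a finite sum by \eqref{supp}.

\begin{prop}\label{local}
Let $M,\Theta\in\cM$.

(i) If $u_k(\Theta)=0$ for all $k\in\Sigma$, then $\chi^\Sigma_{\Theta M}=\Theta\chi^\Sigma_M$.

(ii) For any coset $\cC$ of $\cA_\Sigma$, the part of $\chi_M$ supported on $\cC$ is a finite sum of terms $\chi^\Sigma_{M'}$ with $M'\in\cC$.
\end{prop}

The proof splits the currents according to their poles. Similar decompositions are used in \cite{MY,GTL}, and (i) is close to the residue description of $q$-characters in \cite{N1}.

\begin{proof}
For $f=\sum f_mu^m\in\C[u^{\pm1}]$ put $x_j^\pm(f)=\sum f_mx^\pm_{j,m}$. Fix a weight space of $\Lsh(M)$. Commuting with $h_{j,1}$ and $h_{j,-1}$ shows that the $f$ for which $x_j^\pm(f)$ kills this space form an ideal, which has finite codimension. The Chinese remainder theorem gives a decomposition
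\[
x_j^\pm(f)=\sum_{a\in\C^\times}x^\pm_{(j,a)}(f).
\]
On each weight space the sum is finite, and $x^\pm_{(j,a)}(f)$ depends only on a finite jet of $f$ at $a$. In particular it makes sense for any rational $f$ regular at $a$. For $k=(j,a)$, the relations \eqref{rel} and the residue theorem give
\begin{align}
\phi_i(z)\,x_k^\pm(f)&=x_k^\pm\Bigl(f(u)\Bigl(\frac{q^{B_{ij}}-zu}{1-q^{B_{ij}}zu}\Bigr)^{\pm1}\Bigr)\phi_i(z),\label{L1}\\
[x_k^+(f),x_l^-(f')]&=\frac{\delta_{kl}}{q_j^{-1}-q_j}\mathop{\rm Res}_{z=1/a}(ff')(1/z)\,\phi_j(z)\frac{dz}{z},\label{L2}
\end{align}
where \eqref{L1} is expanded at $z=0$. By \eqref{L1}, $x_k^\pm(f)$ multiplies $\ell$-weights by $([\alpha_j]A_k)^{\pm1}$.

Call \emph{$\Sigma$-module} a finite dimensional space with the following operators, subject to \eqref{L1} and \eqref{L2}: commuting rational functions $\phi_i(z)$, regular and invertible at $0$, and $x_k^\pm(f)$ for $k\in\Sigma$, depending linearly on a finite jet of $f$. The sum of the $\ell$-weight spaces of $\Lsh(M)$ belonging to a coset $\cC$ is a $\Sigma$-module. For $\cC=M\cA_\Sigma$ we denote it by $L^\Sigma(M)$.

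We claim that $L^\Sigma(M)$ is simple. The module $\Lsh(M)$ is spanned by words in the $x_k^-(f)$ applied to the highest vector. The $\ell$-weight of such a word belongs to $M\cA_\Sigma$ only if all its letters are in $\Sigma$. So the highest vector generates $L^\Sigma(M)$. For $k\notin\Sigma$, the operators $x_k^+(f)$ vanish on $L^\Sigma(M)$, because no $\ell$-weight of $\Lsh(M)$ involves a positive power of $A_k$. Hence a vector of $L^\Sigma(M)$ killed by the $x_k^+(f)$, $k\in\Sigma$, is a highest vector of $\Lsh(M)$. The claim follows.

Any simple $\Sigma$-module has an eigenvector $v$ of the $\phi_i(z)$ killed by all $x_k^+(f)$, and the $\ell$-weight of $v$ determines the module. Indeed, suppose that $v'$ is such a vector of the same $\ell$-weight in a second simple module. By \eqref{L1} and \eqref{L2}, the words in the $x^-_k(f)$ applied to $(v,v')$ span a submodule of the direct sum. It contains neither $(v,0)$ nor $(0,v')$, so it is the graph of an isomorphism. A composition series now gives (ii).

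For (i), replace $\phi_i(z)$ by $\Theta_i(z)\phi_i(z)$ and $x^-_{(j,a)}(f)$ by $x^-_{(j,a)}(f(u)\Theta_j(1/u))$. By hypothesis $\Theta_j(1/u)$ is regular and non-zero at $a$ for $(j,a)\in\Sigma$. So this is an invertible operation on $\Sigma$-modules, and it takes $L^\Sigma(M)$ to $L^\Sigma(\Theta M)$.
\end{proof}

We deduce a form of the familiar rank one constraint on $q$-characters (compare \cite{FM}).

\begin{cor}\label{div}
Suppose that $\chi_M=ZF$, where $F$ is a power series in the $X_l$. For $k\in J$ and $m>0$, let $ZF^{k,m}$ be the sum of the terms of $\chi_M$ with $u_k=-m$. Then $F^{k,m}$ is divisible by $(X_k+X_{k^+})^m$.
\end{cor}

\begin{proof}
Let $k=(i,a)$ and $\Sigma=\{k\}$. If $u_k(M')=-m$, then $\chi_{M'}^\Sigma=M'(1+A_k^{-1})^m$. To see this, we may assume by Proposition \ref{local}(i) that $M'=(\Psi_{k^-}/\Psi_k)^m$. Up to a constant, the currents with index $i$ then generate from the highest vector a simple $U_{q_i}(\widehat{\mathfrak{sl}}_2)$-module, which is the $m$-th tensor power of a two-dimensional one \cite{CP}. This gives the formula. Since $u_k(A_k)=0$, the corollary follows from Proposition \ref{local}(ii) and \eqref{AX}.
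\end{proof}

\section{Asymptotic operators and $q$-characters}\label{asym}

\subsection{Examples}

For $\gb=\mathfrak{sl}_2$ we have $X_a=\Psi_a^{-1}\Psi_{aq^{-2}}^{-1}$. The limit of Kirillov--Reshetikhin $q$-characters in \cite[Section 4.1]{HJ} can be rewritten as
\[
\chi_{\Psi_{aq^{-2}}^{-1}}=\Psi_a(X_a+X_{aq^{-2}}+X_{aq^{-4}}+\cdots).
\]
This series and $\chi_{\Psi_a}=\Psi_a$ are the two coordinates of the vector
\[
\Psi_a\ \cdots\begin{pmatrix}1&0\\X_{aq^{-2}}&1\end{pmatrix}\begin{pmatrix}1&0\\X_a&1\end{pmatrix}\begin{pmatrix}1\\0\end{pmatrix}.
\]
Moreover, $\chi_{\Psi_a}$ is the coefficient of $X_{aq^{-2n}}$ in the first series for large $n$.

For $\gb$ of type $B_2$, with $d_1=2$ and $d_2=1$, the unfolded type is $A_3$. Abbreviate $(i,q^m)$ to $(i,m)$. The results below give
\[
\chi_{\Psi_{1,0}^{-1}}=\Psi_{1,6}\sum_{m_3\le m_2<m_1\le6}X_{1,m_3}X_{2,m_2}X_{1,m_1},
\]
where $m_1\in2+4\Z$, $m_2\in2\Z$ and $m_3\in4\Z$. The three congruence classes are the three colours, and the sum is the corner entry of a product of $4\times4$ matrices.

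\subsection{General case}

For $k\in J$ put $y_k(t)=\exp(tf_{c(k)})$ and
\[
g_k=\cdots y_{k-2}(X_{k-2})\,y_{k-1}(X_{k-1})\,y_k(X_k),\qquad \bQ_k=\Psi_k\,g_kv_{c(k)}.
\]
In a finite dimensional module, the entries of $g_k$ are power series of bounded degree in the $X_l$, $l\le k$. By Lemma \ref{word}, $\bQ_k$ does not depend on how elements of equal position are ordered. For a polynomial monomial $Z=\Psi_{k_1}\cdots\Psi_{k_n}$ set
\[
V_Z=\bigotimes_jV_{c(k_j)},\qquad \bQ_Z=\bigotimes_j\bQ_{k_j},\qquad K_Z=\{\varphi(\bQ_Z):\varphi\in V_Z^*\}.
\]
The space $K_Z$ is finite dimensional and graded by $\wt$. Its elements are supported on $Z\cX$, and $K_{ZZ'}$ is spanned by $K_ZK_{Z'}$. Thus $K=\sum_ZK_Z$ is the algebra generated by the coordinates of the $\bQ_k$.

\begin{thm}\label{basis}
The series $\chi_M$ which are supported on $Z\cX$ form a basis of $K_Z$. Consequently the $\chi_M$, $M\in\cM$, form a basis of $K$.
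\end{thm}

The $\chi_M$ are linearly independent, so there are two inclusions to prove. Here is the first.

\begin{prop}\label{incl}
If $\chi_M$ is supported on $Z\cX$, then $\chi_M\in K_Z$.
\end{prop}

\begin{proof}
Write $\chi_M=ZF$. By \eqref{AX}, $F$ is homogeneous in the $X_l$. In a non-trivial product of $A_k^{-1}$ the variable of largest index has negative exponent, so the indices in $F$ are bounded above by those in $M/Z$. Choose an interval $[r,s]\subset J$ containing $k_1,\dots,k_n$, with $s$ above all indices in $F$. Let $F_r$ be the polynomial obtained from $F$ by setting $X_l=0$ for $l<r$.

Let $\tB\subset\tG$ be the Borel subgroup corresponding to the $e_c$, and $P_l\supset\tB$ the minimal parabolic subgroup of type $c(l)$. Consider the Bott--Samelson variety and the vectors
\[
\mathcal B=P_r\times^{\tB}\cdots\times^{\tB}P_s/\tB,\qquad
\mathbf v(p_r,\dots,p_s)=\bigotimes_jp_r\cdots p_{k_j}v_{c(k_j)}.
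\]
The lines $\C\mathbf v$ form a line bundle on $\mathcal B$; let $\mathcal L$ be its dual. The Borel--Weil theorem of Lakshmibai, Littelmann and Magyar \cite{LLM}, valid for arbitrary words, identifies $H^0(\mathcal B,\mathcal L)^*$ with the span of the vectors $\mathbf v$, the generalized Demazure module. So every global section of $\mathcal L$ comes from a linear form on $V_Z$.

The points $y(X)=(y_l(X_l))_{r\le l\le s}$ form an open cell of $\mathcal B$. On it, define a section $\varsigma$ of $\mathcal L$ by $\varsigma(\mathbf v(y(X)))=F_r(X)$. We show that $\varsigma$ has no poles.

The complement of the cell is the union over $k\in[r,s]$ of the irreducible codimension one loci where $p_l\in y_l(\C)$ for $l<k$ and $p_k=\dot s_{c(k)}$. Fix $k$, let $c=c(k)$, and use matrices for the subgroup $SL_2$ of type $c$. In the chart
\[
p_k=\begin{pmatrix}\epsilon&-1\\1&0\end{pmatrix},\qquad p_l=y_l(\xi_l)\quad(l\ne k),
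\]
the hyperplane $\epsilon=0$ is dense in the $k$-th locus. Put $b(t)=\left(\begin{smallmatrix}t&-1\\0&1/t\end{smallmatrix}\right)\in\tB$. Then $p_k=y_k(1/\epsilon)b(\epsilon)$ and
\[
b(t)y_l(\xi)=\begin{cases}
y_l\bigl(\frac1{t-\xi}-\frac1t\bigr)\,b(t-\xi)&\text{if }c(l)=c,\\
y_l(t\xi)\,b(t)&\text{if }c(l)\sim c,\\
y_l(\xi)\,b(t)&\text{otherwise.}
\end{cases}
\]
Moving $b(\epsilon)$ to the right, we obtain for $l\ge k$
\[
p_r\cdots p_l=y_r(X_r)\cdots y_l(X_l)\,b(t_l),\qquad t_l=\epsilon-\sum_{k<l'\le l,\ c(l')=c}\xi_{l'},
\]
where the $X_l$ are read off from these rules. Therefore
\[
\varsigma(\mathbf v(p_r,\dots,p_s))=F_r(X)\prod_{l\ge k,\ c(l)=c}t_l^{u_l(Z)}.
\]
We have $t_l=\epsilon$ for $k\le l<k^+$, while $t_l$ has order $0$ along $\epsilon=0$ for $l\ge k^+$. So the last product has order $u_k(Z)$, and comparison with \eqref{uX} shows that $X_l$ has order $u_k(X_l)$. Thus the terms of $ZF_r$ with $u_k\ge0$ contribute no pole.

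By Corollary \ref{div}, the terms with $u_k=-m<0$ add up to $(X_k+X_{k^+})^m$ times a sum of terms with $u_k=0$. If $k^+>s$ this sum vanishes, since $F_r$ does not involve $X_{k^+}$. If $k^+\le s$, then $X_k+X_{k^+}=1/t_{k^+}$ has order $0$. In both cases there is no pole. As $\mathcal B$ is smooth, $\varsigma$ is a global section.

Hence the $\varphi\in V_Z^*$ for which $Z^{-1}\varphi(\bQ_Z)$ and $F$ agree modulo the $X_l$, $l<r$, form a non-empty affine subspace. These subspaces decrease as $r\to-\infty$, so they have a common point.
\end{proof}

\subsection{Asymptotic operators}

Write $\langle\chi:M\rangle$ for the coefficient of $M$ in a series $\chi$. For $c\in\tI$ and $M\in\cM$ we have
\begin{equation}\label{stable}
\langle\bQ_Z:MX_l\rangle=f_c\langle\bQ_Z:M\rangle\quad\text{for all sufficiently small $l$ of colour $c$.}
\end{equation}
Indeed, if $M\in Z\cX$ it suffices to take $l$ below $k_1,\dots,k_n$ and below the indices in $M/Z$. Otherwise both sides vanish for small $l$. We may therefore define an operator $E_c$ on $K$ by
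\[
\langle E_c\chi:M\rangle=\lim_{l\to-\infty,\ c(l)=c}\langle\chi:MX_l\rangle.
\]
It preserves coefficientwise inequalities, and
\begin{equation}\label{Ef}
E_c\,\varphi(\bQ_Z)=\varphi(f_c\bQ_Z).
\end{equation}
In particular $E_c$ is a derivation. Let $D_Z\subset V_Z$ be the span of the coefficients of $\bQ_Z$. By \eqref{stable} it is stable under $\n$, and so $D_{\Psi_k}=V_{c(k)}$.

\begin{prop}\label{positive}
If $\chi_M$ is supported on $Z\cX$, then $E_c\chi_M$ is a finite sum of series $\chi_{M'}$ supported on $Z\cX$.
\end{prop}

\begin{proof}
Write $M'\preceq M''$ if $M'/M''$ is a product of $A_k^{-1}$. Intervals for this order are finite. The monomials of $E_c\chi_M\in K_Z$ all have the same $\wt$, and their indices are bounded above. By \eqref{AX} they are all $\preceq M_0$ for some $M_0\in Z\cX$. Hence there is a unique, possibly infinite, expansion
\[
E_c\chi_M=\sum_{M'\preceq M_0}n_{M'}\chi_{M'}.
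\]

Fix $M_1\preceq M_0$, and choose a finite $\Sigma$ with $M_1\in\cC=M_0\cA_\Sigma$. If $M''\preceq M'\preceq M_0$ and $M''\in\cC$, then $M'\in\cC$. So the part of $E_c\chi_M$ on $\cC$ is $\sum_{M'\in\cC}n_{M'}\chi^\Sigma_{M'}$.

Take $l$ of colour $c$ sufficiently small. Then $u_k(X_l)=0$ for $k\in\Sigma$, and $X_l\cC\cap Z\cX=X_l(\cC\cap Z\cX)$. Moreover the limit defining $E_c\chi_M$ is attained at $l$ for all monomials of the finite set $\cC\cap Z\cX$. By Proposition \ref{local}(i), the part of $\chi_M$ on $X_l\cC$ is therefore
\[
X_l\sum_{M'\in\cC}n_{M'}\chi^\Sigma_{M'}=\sum_{M'\in\cC}n_{M'}\chi^\Sigma_{X_lM'}.
\]
Such an expansion is unique by triangularity. So $n_{M_1}$ is a non-negative integer by Proposition \ref{local}(ii).

There is thus no cancellation, and each $\chi_{M'}$ which occurs is supported on $Z\cX$. By Proposition \ref{incl} there are at most $\dim K_Z$ of them.
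\end{proof}

\begin{proof}[Proof of Theorem \ref{basis}]
Let $K'_Z\subset K_Z$ be the span of the $\chi_M$ supported on $Z\cX$. A product $\chi_M\chi_{M'}$ is a sum of series $\chi_{M''}$ without cancellation. As in the last proof, this gives $K'_ZK'_{Z'}\subset K'_{ZZ'}$. It is therefore enough to show $K'_Z=K_Z$ for $Z=\Psi_{k^*}$.

By \eqref{supp}, $K'_Z$ contains $\chi_{\Psi_k^{-1}}$. Hence $-\varpi_{c(k)}$ is a weight of $V_{c(k^*)}$, and $|\varpi_{c(k)}|\le|\varpi_{c(k^*)}|$. Since $c(k)\mapsto c(k^*)$ permutes the finite set $\tI$, all these inequalities are equalities. The weight $-\varpi_{c(k)}$ is then extremal and antidominant, so it is the lowest weight. Thus
\begin{equation}\label{low}
\chi_{\Psi_k^{-1}}\text{ is the coordinate of $\bQ_{k^*}$ along a lowest weight vector.}
\end{equation}
This linear form generates $V_Z^*$ under the $f_c$. By \eqref{Ef}, $\chi_{\Psi_k^{-1}}$ generates $K_Z$ under the $E_c$. But $K'_Z$ is stable under the $E_c$ by Proposition \ref{positive}, so $K'_Z=K_Z$. The statement on $K$ follows from \eqref{supp}.
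\end{proof}

\subsection{The action of $\tG$}

\begin{prop}\label{action}
The group $\tG$ acts on $K$ by algebra automorphisms, in such a way that the maps $V_Z^*\to K$, $\varphi\mapsto\varphi(\bQ_Z)$, are equivariant.
\end{prop}

\begin{proof}
We must show that the kernel of $\mathrm{Sym}(\bigoplus_kV_{c(k)}^*)\to K$ is stable under $\tg$. For $f_c$ this follows from \eqref{Ef}. For $e_c$, put
\[
S_k=\sum_{l\le k,\ c(l)=c}X_l,\qquad \partial M=M\sum_{c(k)=c}u_k(M)S_k.
\]
The derivation $\partial$ extends termwise to series supported on any $Z\cX$. By Lemma \ref{word}, $\partial X_k$ equals $-(S_k+S_{k-1})X_k$ if $c(k)=c$, equals $S_kX_k$ if $c(k)\sim c$, and is $0$ otherwise. In each case, with $y=y_k(X_k)$, one finds
\[
y^{-1}(e_c+S_{k-1}h_c)y-(\partial X_k)f_{c(k)}=e_c+S_kh_c.
\]
Induction on $k$, modulo the $X_l$ with $l<r$ for arbitrary $r$, gives $e_cg_k-\partial g_k=g_k(e_c+S_kh_c)$. Applying this to $v_{c(k)}$ we get $e_c\bQ_k=\partial\bQ_k$. So the kernel is stable under $e_c$.
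\end{proof}

\section{Chamber modules and character formulas}\label{cham}

\subsection{The modules $L(T_wZ)$}

Following \cite{FH2}, let $T_i$ be the automorphism of $\cM$ which sends $\Psi_{i,a}$ to $\Psi_{i,a}X_{i,a}$ and fixes $\Psi_{j,a}$ for $j\ne i$. For $w\in W$, let $T_w$ be the product of the $T_i$ along a reduced word. For $w\in\tW$, let $Q_{w,k}$ be the coordinate of $\bQ_k$ along the extremal vector $\dot wv_{c(k)}$. Explicitly,
\[
Q_{w,k}=\Psi_k\sum_{(n_l)_{l\le k}}\bigl\langle(\dot wv_{c(k)})^*,\ \cdots f_{c(k-1)}^{n_{k-1}}f_{c(k)}^{n_k}v_{c(k)}\bigr\rangle\prod_{l\le k}\frac{X_l^{n_l}}{n_l!},
\]
where the $n_l\ge0$ are almost all zero.

\begin{thm}\label{chamber}
Let $Z=\Psi_{k_1}\cdots\Psi_{k_n}$, $\lambda=\deg Z$ and $w\in W$. Then $\chi_{T_wZ}=Q_{w,k_1}\cdots Q_{w,k_n}$, and
\begin{align}
\tilde\chi(\Lsh(T_wZ))&=\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-\max\{0,-(w\lambda,\alpha)\}},\label{prodS}\\
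\tilde\chi(L(T_wZ))&=\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-|(w\lambda,\alpha)|}.\label{prodB}
\end{align}
If $Z_1,\dots,Z_m$ are polynomial, have their parameters in $m$ distinct cosets of $q^\Z$, and $w_1,\dots,w_m\in W$, then
\begin{equation}\label{cosets}
\chi_{(T_{w_1}Z_1)\cdots(T_{w_m}Z_m)}=\chi_{T_{w_1}Z_1}\cdots\chi_{T_{w_m}Z_m}.
\end{equation}
\end{thm}

\begin{proof}
For any $w\in\tW$, the weight $w(\wt Z)$ has multiplicity one in $V_Z$. The corresponding component of $K_Z$ is spanned by $\prod_jQ_{w,k_j}$, which is non-zero because $D_{\Psi_k}=V_{c(k)}$. By Theorem \ref{basis}, this product is proportional to some $\chi_M$. The group $\tW$ is a direct product over the cosets in $\Omega$, so the remark applies with a different element of $W$ on each coset. Comparing highest terms, and using Theorem \ref{thHN} for \eqref{prodB}, we are reduced to proving $Q_{w,k}=\chi_{T_w\Psi_k}$ and \eqref{prodS} for $Z=\Psi_k$.

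We use induction on the length of $w\in W$, the case $w=1$ being clear. Assume the result for $w$, and let $w\alpha_i>0$. Nothing changes from $w$ to $ws_i$ unless $k=(i,a)$. In that case put $c=c(k)$. By Lemma \ref{word},
\begin{align*}
\bQ_{k^-}\wedge\bQ_k&=\Psi_{k^-}\Psi_kX_k\cdot g_{k-1}(v_c\wedge f_cv_c),\\
\bigotimes_{l\in N(k)}\bQ_l&=\Psi_{k^-}\Psi_kX_k\cdot g_{k-1}\bigotimes_{c'\sim c}v_{c'}.
\end{align*}
On the right, $g_{k-1}$ is applied to two highest weight vectors of the same weight $2\varpi_c-\beta_c$. So the coordinates along their images under $\dot w$ agree. Since $w\beta_c>0$, we have $\dot wf_cv_c=\dot w'v_c$ for $w'=ws_c$, and $w'\varpi_c=ws_i\varpi_c$. We obtain
\begin{equation}\label{QQ}
Q_{ws_i,k}\,Q_{w,k^-}-Q_{ws_i,k^-}\,Q_{w,k}=\prod_{l\in N(k)}Q_{w,l}.
\end{equation}
(This is the minor identity of \cite{FZ}; the same two vectors are used in \cite{KLLPW}.)

Write $Q_{w,k}=\chi_M$ and $Q_{ws_i,k}=\gamma\chi_{M'}$ with $\gamma\in\C^\times$. Then $\deg M-\deg M'=w\alpha_i^\vee$. As $\sigma$ fixes the lifts of elements of $W$, replacing $k$ by $k^-=\tau^{d_i}k$ amounts to applying $\tau^{d_i}$ to these series. The two products on the left of \eqref{QQ} thus have highest monomials $M'\,\tau^{d_i}M$ and $M\,\tau^{d_i}M'$. By \eqref{rho}, the value of $\rho$ on the first exceeds its value on the second by the positive root $w\alpha_i$. Comparing the terms of \eqref{QQ} with largest $\rho$ gives $\gamma=1$ and
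\[
M'=T_w\Bigl(\Psi_{k^-}^{-1}\prod_{l\in N(k)}\Psi_l\Bigr)=T_wT_i\Psi_k.
\]

Let $\theta_{w,j}=\tilde\chi(\Lsh(T_w\Psi_{j,b}))$, which does not depend on $b$. Replace each monomial $M''$ in \eqref{QQ} by $[\rho(M'')]$. This gives
\[
(1-[-w\alpha_i])\,\theta_{ws_i,i}\,\theta_{w,i}=\prod_{j\ne i}\theta_{w,j}^{-C_{ij}}.
\]
It remains to check that the products \eqref{prodS} obey this recursion. Fix $\alpha\in\Delta_+$, and put $n_j=(w\omega_j^\vee,\alpha)$ and $n_i'=(ws_i\omega_i^\vee,\alpha)$. Then $n_i+n_i'=-\sum_{j\ne i}C_{ij}n_j$. If $\alpha\ne w\alpha_i$, the roots $w^{-1}\alpha$ and $s_iw^{-1}\alpha$ have the same sign, so this relation persists after applying $n\mapsto\max\{0,-n\}$. If $\alpha=w\alpha_i$, then all $n_j\ge0$ and $n_i'=-1$, which accounts for the factor $1-[-w\alpha_i]$.
\end{proof}

By \eqref{low} we have $T_{w_0}\Psi_{k^*}=\Psi_k^{-1}$. So $Q_{w_0,(i,a)^*}$ is a closed expression for the $q$-character of $L^-_{i,a}$, that is, for the limit in \cite[Theorem 6.1]{HJ}.

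\subsection{Extended $QQ$-system and Baxter relations}

The following relations were conjectured in \cite{FH2}. Recall that $Y_{i,a}=[\omega_i]\Psi_{i,aq_i^{-1}}\Psi_{i,aq_i}^{-1}$.

\begin{cor}\label{FHconj}
Let $w\in W$, and write $\mathsf Q_{w,k}=[\Lsh(T_w\Psi_k)]$.

(i) If $w\alpha_i>0$ and $k=(i,a)$, then in the Grothendieck ring of the shifted category $\cO$,
\[
\mathsf Q_{ws_i,k}\,\mathsf Q_{w,k^-}-[-w\alpha_i]\,\mathsf Q_{ws_i,k^-}\,\mathsf Q_{w,k}=\prod_{l\in N(k)}\mathsf Q_{w,l}.
\]

(ii) Let $V$ be a finite dimensional $U_q(\g)$-module of type $1$. The substitution
\[
Y_{i,a}\longmapsto[w\omega_i]\,\frac{[L(T_w\Psi_{i,aq_i^{-1}})]}{[L(T_w\Psi_{i,aq_i})]}
\]
turns $\chi_q(V)$ into $[V]$. After clearing denominators, this is an identity in the Grothendieck ring of $\cO$. It also holds with $\Lsh$ in place of $L$.
\end{cor}

\begin{proof}
The $q$-character maps are injective ring morphisms \cite{HJ,H}. Constants are restored by the substitution $M\mapsto[\rho(M)]M$, which sends $\chi_M$ to $[\rho(M)]\chi_q(\Lsh(M))$ and $\Psi_{i,aq_i^{-1}}/\Psi_{i,aq_i}$ to $Y_{i,a}$. It turns \eqref{QQ} into (i).

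For (ii), let $\chi\in K$ be $\chi_q(V)$ with constants erased. It has $\wt=0$. Being a finite sum, it is killed by all $E_c$. So $\chi$ is invariant under the action of Proposition \ref{action}. Now $\chi$ is a Laurent polynomial in the ratios $\Psi_{k^-}/\Psi_k$, and $\dot w$ sends $\Psi_k$ to $Q_{w,k}$. Clearing denominators and applying $\dot w$, we find that $\chi$ is the same Laurent polynomial in the ratios $Q_{w,k^-}/Q_{w,k}$. For $k=(i,aq_i)$, the highest monomial of this ratio has $\rho=d_iw\omega_i^\vee=w\omega_i$ by \eqref{rho}. This proves the statement for $\Lsh$. The factor in Theorem \ref{thHN} cancels in each ratio, which gives it for $L$.
\end{proof}

\subsection{Least affinizations in type $F_4$}

Let $\gb$ be of type $F_4$, with nodes $1,2,3,4$ along the diagram and $d_1=d_2=2$. Let $d(i,j)$ be the distance between two nodes when the three edges have lengths $2,2,1$. For $i\ne j$ put $P_{ij}(a)=\Psi_{i,a}^{-1}\Psi_{j,aq^{d(i,j)}}$. Choose a strictly monotone sequence of nodes $j_1,\dots,j_s$, and $a_0,\dots,a_s$ in distinct cosets of $q^\Z$. Up to constants, the monomials
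\[
M=\Psi_{j_1,a_0}\,P_{j_1j_2}(a_1)\cdots P_{j_{s-1}j_s}(a_{s-1})\,\Psi_{j_s,a_s}^{-1}
\]
are the highest $\ell$-weights of the least affinizations of generic parabolic Verma modules \cite{MY}.

\begin{cor}\label{MYconj}
We have $\tilde\chi(L(M))=\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{-\max_r(\omega_{j_r}^\vee,\alpha)}$.
\end{cor}

This is the $F_4$ case of \cite[Conjectures 6.1 and 6.3]{MY}. The case $s=1$ is in \cite{Le}, and types $ABC$ and $G_2$ are treated in \cite{Na1,LN}. See \cite{Na2} for a recent geometric study of minimal affinizations.

\begin{proof}
Write $i_m$ for $\Psi_{i,aq^m}$. The operators $T_i$ act by
\begin{align*}
T_1(1_m)&=1_{m-4}^{-1}2_{m-2},& T_2(2_m)&=2_{m-4}^{-1}1_{m-2}3_{m-2},\\
T_3(3_m)&=3_{m-2}^{-1}2_{m-2}2_m4_{m-1},& T_4(4_m)&=4_{m-2}^{-1}3_{m-1}.
\end{align*}
Applying them in the order shown, read from left to right, gives
\begin{gather*}
1_{18}\xrightarrow{1}1_{14}^{-1}2_{16}\xrightarrow{2}2_{12}^{-1}3_{14}\xrightarrow{34}4_{11}^{-1}2_{14}\xrightarrow{231234}4_5^{-1}1_{10}\xrightarrow{123}3_4^{-1}2_6\xrightarrow{2}2_2^{-1}1_4,\\
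2_{12}^{-1}3_{14}\xrightarrow{321}1_8^{-1}4_{13},\qquad 4_{11}^{-1}2_{14}\xrightarrow{2312312}2_4^{-1}4_7,\\
2_{18}\xrightarrow{21}1_{12}^{-1}3_{16}\xrightarrow{3234323123423123}3_2^{-1}1_6,\\
4_{18}\xrightarrow{4}4_{16}^{-1}3_{17}\xrightarrow{3231234323123}3_1^{-1}4_2.
\end{gather*}
At every step $T_i$ is applied to a monomial whose $i$-th component has positive degree, so the words are reduced. Hence each of the twelve $P_{ij}(a)$ has the form $T_w\Psi_k$.

Put $n_r=(\omega_{j_r}^\vee,\alpha)$. Since $\deg M=0$, the modules $L(M)$ and $\Lsh(M)$ have the same character. By \eqref{cosets} and \eqref{prodS}, it is a product in which $(1-[-\alpha])^{-1}$ has exponent
\[
\sum_{r<s}\max\{0,n_r-n_{r+1}\}+n_s.
\]
The coefficient sequence of each of the $24$ positive roots of $F_4$ is unimodal. So this exponent equals $\max_rn_r$.
\end{proof}

\section{Rationality of characters}\label{rat}

We return to an arbitrary type and prove Theorem \ref{main}. Let $M\in\cM$, $\nu^-=\deg M^-$ and $Z=M^+(M^-)^*$. By \eqref{supp} and Proposition \ref{incl}, we can write $\chi_M=\varphi(\bQ_Z)$.

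\subsection{A nilpotency bound}

\begin{lem}\label{nil}
If $\alpha\in\Delta_+$ and $n>(\nu^-,\alpha)$, then $\varphi$ vanishes on $(\n_\alpha)^nD_Z$.
\end{lem}

\begin{proof}
Let $\lambda=\wt M^-$, a dominant weight of $\tg$ with $p(\lambda)=\nu^-$. The derivation $E_c$ kills $M^+$. By \eqref{low}, $E_c^2$ kills $\chi_{\Psi_k^{-1}}$, and $E_c$ does so unless $c=c(k)$. Hence $E_c^{(\lambda,\beta_c)+1}$ kills the right side of \eqref{upper}. Since $E_c$ preserves inequalities, this power also kills $\chi_M$. By \eqref{Ef}, $\varphi$ vanishes on $\mathcal I D_Z$, where
\[
\mathcal I=\sum_{c\in\tI}f_c^{(\lambda,\beta_c)+1}U(\n).
\]

The antipode of $U(\n)$ maps $\mathcal I$ onto the annihilator of the highest weight vector in the simple $\tg$-module of highest weight $\lambda$ \cite[Section 21.4]{Hu}. So $\mathcal I$ contains $f_\beta^{(\lambda,\beta)+1}$ for every positive root $\beta$ and every $f_\beta\in\tg_{-\beta}$. The root vectors in $\n_\alpha$ commute. By \eqref{orbit}, any product of more than $(\nu^-,\alpha)$ of them is divisible by one of these powers, and thus lies in $\mathcal I$.
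\end{proof}

\subsection{Specialization of the infinite product}

Let $R$ be the group algebra of $\frac12P^\vee$ over $\C$. Let $\widehat R$ be its completion, consisting of series with finitely many terms of height above any given bound. For $\alpha\in\Delta_+$, let $R_\alpha\subset\widehat R$ be obtained from $R$ by inverting $1-[-\alpha']$ for all positive roots $\alpha'\ne\alpha$. The elements $1-[-\alpha]$ are pairwise coprime in the factorial ring $R$, so $\bigcap_\alpha R_\alpha=R$.

We specialize each monomial $M'$ to $[\rho(M')]$. By \eqref{rho}, the entries of the $g_k$ converge in $\widehat R$, and $\chi_M$ becomes $[\rho(M)]\tilde\chi(\Lsh(M))$. Choose an integer $m$ below the positions of all factors of $Z$. Let $g\in\exp(\n\otimes\widehat R)$ be the specialization of the ordered product of the $y_l(X_l)$ with $\pos(l)\le m$. Then
\begin{equation}\label{spec}
[\rho(M)]\,\tilde\chi(\Lsh(M))=\varphi(g\,\mathbf u),\qquad\mathbf u\in D_Z\otimes R,
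\end{equation}
where $\mathbf u$ is the specialization of $\bQ_Z$ after setting $X_l=0$ for $\pos(l)\le m$.

\begin{lem}\label{factor}
For each $\alpha\in\Delta_+$ we can write $g=\exp(\xi)\,g'$, with $g'\in\exp(\n\otimes R_\alpha)$ and $(1-[-\alpha])\xi\in\n_\alpha\otimes R_\alpha$.
\end{lem}

\begin{proof}
Let $\vartheta$ be the $\widehat R$-linear automorphism of $\n\otimes\widehat R$ given by $f_c\mapsto[-\alpha_i^\vee]f_{\sigma c}$ for $c\in\tI_i$. By \eqref{rho}, it takes the specialization of $y_l(X_l)$ to that of $y_{\tau l}(X_{\tau l})$. So $\vartheta(g)$ is the product over $\pos(l)\le m-2$, and
\[
b:=\vartheta(g)^{-1}g\in\exp(\n\otimes R).
\]
On $\n_{\alpha'}$ we have $\vartheta=[-\alpha'^\vee]\sigma$. Lemma \ref{fold} gives $\vartheta^{d_{\alpha'}}=[-\alpha']$ there, and hence
\[
(1-\vartheta)^{-1}=\frac{1+\vartheta+\dots+\vartheta^{d_{\alpha'}-1}}{1-[-\alpha']}\quad\text{on }\n_{\alpha'}\otimes\widehat R.
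\]

For $\zeta\in\n_{\alpha'}\otimes R_\alpha$, replacing $b$ by $\exp(\vartheta\zeta)\,b\exp(-\zeta)$ changes $\log b$ by $(\vartheta-1)\zeta$ plus terms of greater height in $\n$. If $\alpha'\ne\alpha$, then $1-\vartheta$ is invertible on $\n_{\alpha'}\otimes R_\alpha$. Proceeding by increasing height, we can therefore remove all components of $\log b$ outside $\n_\alpha$. We obtain
\[
\vartheta(g')\,b\,g'^{-1}=\exp\eta,\qquad g'\in\exp(\n\otimes R_\alpha),\quad\eta\in\n_\alpha\otimes R_\alpha.
\]

Put $\xi=(1-\vartheta)^{-1}\eta$. As $\n_\alpha$ is abelian, $g''=\exp(\xi)g'$ satisfies $\vartheta(g'')^{-1}g''=b$. Thus $g''g^{-1}$ is fixed by $\vartheta$. Since $1-\vartheta$ is invertible on $\n\otimes\widehat R$, we get $g''=g$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $\alpha\in\Delta_+$ and factor $g$ as in Lemma \ref{factor}. The space $D_Z$ is $\n$-stable, so $g'\mathbf u\in D_Z\otimes R_\alpha$. By \eqref{spec} and Lemma \ref{nil},
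\[
[\rho(M)]\,\tilde\chi(\Lsh(M))=\sum_{n=0}^{(\nu^-,\alpha)}\frac{\varphi(\xi^ng'\mathbf u)}{n!}\ \in\ (1-[-\alpha])^{-(\nu^-,\alpha)}R_\alpha.
\]
It follows that
\[
N_{\Psib}:=\tilde\chi(\Lsh(M))\prod_{\alpha\in\Delta_+}(1-[-\alpha])^{(\nu^-,\alpha)}
\]
lies in every $R_\alpha$, hence in $R$. It is also a power series in the $[-\alpha_i]$ with integer coefficients and constant term $1$. So it is a polynomial, and \eqref{mainS} holds. Theorem \ref{thHN} gives \eqref{mainB}.

Finally, suppose that no coset of $q^\Z$ contains both a zero and a pole. We have $M=M^+\cdot T_{w_0}((M^-)^*)$. Apply \eqref{cosets} with $w_r=1$ on the cosets of the zeros and $w_r=w_0$ on the cosets of the poles. Then \eqref{prodS} gives $N_{\Psib}=1$. \qed

\end{document}
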